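\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bom}{\bm{\omega}}
\newcommand{\bphi}{\bm{\varphi}}
\newcommand{\bpsi}{\bm{\psi}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{Vorticity estimates up to a no-slip wall for weak solutions of the Navier-Stokes equations}
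\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the a priori estimates of Constantin and Lions for the three-dimensional Navier-Stokes equations to smooth bounded domains with no-slip boundary conditions. For every Leray-Hopf solution with $H^1$ initial velocity, the vorticity belongs to $L^\infty(0,T;L^1(\Omega))$, and the second derivatives of the velocity belong to the Lorentz space $L^{4/3,4}$ up to the boundary. The wall shear stress is bounded in $L^{3/2,3}$ uniformly in the viscosity, without averaging in time. These results follow from an $L^1$ estimate on the wall for the Stokes pressure, the pressure generated by the commutator of the Laplacian and the Leray projection.
\end{abstract}

\section{Introduction}
This paper concerns a priori estimates for weak solutions of
\begin{subequations}\label{NS}
\begin{align}
\partial_t\bu+(\bu\cdot\nabla)\bu-\nu\Delta\bu+\nabla p=\mathbf 0&\quad\text{in }Q_T=(0,T)\times\Omega,\\
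\dv\bu=0&\quad\text{in }Q_T,\\
\bu=\mathbf 0&\quad\text{on }\Sigma_T=(0,T)\times\Gamma,
\end{align}
\end{subequations}
with $\bu(0)=\bu_0$. Here $\Omega\subset\mathbb R^3$ is a bounded connected open set with $C^\infty$ boundary $\Gamma$, and $\nu>0$ is the viscosity. We write $\bn$ for the outer unit normal and $\bom=\curl\bu$ for the vorticity.

Apart from the energy inequality, few estimates are known for large weak solutions. Treating the convection term as a force and applying maximal regularity for the Stokes system gives $\nabla^2\bu\in L^{5/4}(Q_T)$ \cite{Sol,GS}. When there is no boundary, the transport structure of the vorticity equation gives more. Constantin \cite{Con} obtained $\bom\in L^\infty(0,T;L^1)$ and $\nabla^2\bu\in L^{4/3-\epsilon}$ for periodic flows, and Lions \cite{Lions} reached $\nabla^2\bu\in L^{4/3,\infty}$. Blow-up methods then led to local estimates of higher derivatives \cite{Vas,CV}, and to $\nabla^2\bu\in L^{4/3,s}_{\rm loc}$ for all $s>4/3$ for suitable solutions \cite{VY21}. Yang \cite{Yang} developed this approach in bounded domains, with estimates that degenerate at the boundary.

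Much less is known at a no-slip wall. To the best of our knowledge, $5/4$ has remained the best space-time exponent for $\nabla^2\bu$ up to the boundary, and the $L^1$ bound on the vorticity has remained open in three dimensions. (See \cite{Mae,Abe} for the vorticity equation in the half-plane.) On the wall itself, maximal regularity gives $\bom\in L^{4/3}(\Sigma_T)$, with a bound for the shear stress $\nu\bom$ that blows up as $\nu\to0$. Vasseur and Yang \cite{VY23,VY24} found a bound of weak $L^{3/2}$ type that is uniform in $\nu$. It applies to averages of $\nu\bom$ over parabolic boxes which depend on the solution.

The obstacle is that the wall creates vorticity. On $\Gamma$ one has $\nu\,\bn\times\curl\bom=-\bn\times\nabla p$, so the vorticity flux is a tangential pressure gradient \cite{Lig}. For a weak solution, maximal regularity does not provide a trace of $\nabla p$. Moreover, the pressure prevents the usual local parabolic smoothing at the boundary \cite{Kang}.

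We take the notion of Stokes pressure from the analysis of splitting schemes. Liu, Liu and Pego \cite{LLP} isolated the wall contribution to the pressure as a commutator, the Stokes pressure, and showed that it is dominated by the viscous term. Li and Shen \cite{LS} combined this domination with an energy bound to carry a global estimate over from the periodic setting \cite{HS21} to no-slip walls; see \cite{HS26} for higher-order schemes. We seek a similar extension for weak solutions. The inequality of \cite{LLP} requires $\bu\in H^2$, so we need a substitute for it at the level of the energy. We show that the tangential gradient of the Stokes pressure is dominated, in $L^1$ on the wall, by the viscous dissipation.

The following results hold for every Leray-Hopf solution with $\bu_0\in H^1_0$, with constants that depend only on $\Omega$ (Theorem \ref{main}).
\begin{itemize}
\item The wall values of $p$ and $\nu\nabla\bu$ lie in $L^1(0,T;W^{1,1}(\Gamma))$, and $\bom\in L^\infty(0,T;L^1(\Omega))$.
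\item $\nabla^2\bu\in L^{4/3,4}(Q_T)\subset L^{4/3,\infty}(Q_T)$. The exponent up to the boundary thus rises from $5/4$ to the value $4/3$ known without boundaries.
\item The wall shear stress is bounded in $L^{3/2,3}(\Sigma_T)$ uniformly as $\nu\to0$. Compared with \cite{VY23,VY24}, no averaging is needed and the Lorentz index is finite.
\end{itemize}

Section 2 collects notation and tools. Section 3 contains the wall estimate for the linear Stokes system, and Section 4 the estimates for \eqref{NS}. Section 5 gives a consequence for the vanishing viscosity limit.

\section{Preliminaries}
Constants $C$ and $c$ depend only on $\Omega$. The inner product and norm of $L^2(\Omega)$ are $(\cdot,\cdot)$ and $\|\cdot\|$, and the norms of $L^s(\Omega)$ and $W^{k,s}(\Omega)$ are $\|\cdot\|_s$ and $\|\cdot\|_{k,s}$. Repeated indices are summed. We denote by $\nabla_\Gamma$ the tangential gradient and put
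\[
\|h\|_\Gamma=\int_\Gamma\big(|h|+|\nabla_\Gamma h|\big)\,dS .
\]
If $h^*$ is the decreasing rearrangement of $|h|$, the Lorentz quasi-norm is given by
\[
\|h\|_{L^{m,s}}^s=\int_0^\infty\big(\tau^{1/m}h^*(\tau)\big)^s\frac{d\tau}{\tau}
=m\int_0^\infty M^s\,\big|\{|h|>M\}\big|^{s/m}\,\frac{dM}{M}.
\]

Let $\mathbf H$ and $\mathbf V$ be the closures in $L^2$ and $H^1$ of the space $C^\infty_{c,\sigma}$ of smooth solenoidal fields with compact support in $\Omega$. With $d(x)=\operatorname{dist}(x,\Gamma)$, Hardy's inequality reads
\begin{equation}\label{hardy}
\|\bv/d\|\le C\|\nabla\bv\|,\qquad \bv\in H^1_0(\Omega)^3 .
\end{equation}

Throughout the paper we fix
\[
q=6/5 .
\]
The Leray projection $\cP$ is bounded on $L^s$, $1<s<\infty$, and on $W^{1,q}$. Put $L^q_\sigma=\cP L^q$, and let $A=-\cP\Delta$ be the Stokes operator with domain $D(A)=W^{2,q}\cap W^{1,q}_0\cap L^q_\sigma$. It generates an analytic and exponentially decaying semigroup, and $D(A^k)\subset W^{2k,q}$ \cite{Giga}. Following \cite{LLP}, we define the Euler pressure of $\bff\in L^q$ and the Stokes pressure of $\bv\in D(A)$ by
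\begin{equation}\label{press}
\nabla p_e(\bff)=(I-\cP)\bff,\qquad
\nabla p_s(\bv)=(\Delta\cP-\cP\Delta)\bv=(I-\cP)\Delta\bv .
\end{equation}
Both are normalized to have mean zero on $\Gamma$. Note that $p_s(\bv)=0$ for $\bv\in C^\infty_{c,\sigma}$.

We use maximal regularity for the Stokes system
\begin{equation}\label{stokes}
\partial_t\bv-\Delta\bv+\nabla p=\bff,\qquad\dv\bv=0,\qquad\bv|_\Gamma=\mathbf 0,\qquad\bv(0)=\bv_0 .
\end{equation}
The space of initial values is $X=(L^q_\sigma,D(A))_{1/6,q}$. Since $1/3<1/q$, it equals $W^{1/3,q}\cap L^q_\sigma$ \cite{Ama}. Hence
\begin{equation}\label{X}
\|\bv\|_X\le C\|\bv\|_q^{2/3}\|\bv\|_{1,q}^{1/3},\qquad\bv\in W^{1,q}\cap L^q_\sigma ,
\end{equation}
whether or not the tangential trace of $\bv$ vanishes.

\begin{lemma}[\cite{Sol,GS}]\label{MR}
Let $\bv_0\in X$ and $\bff\in L^q((0,\infty)\times\Omega)$. Then
\begin{equation}\label{duhamel}
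\bv(t)=e^{-tA}\bv_0+\int_0^te^{-(t-s)A}\cP\bff(s)\,ds,\qquad p=p_e(\bff)+p_s(\bv)
\end{equation}
solve \eqref{stokes}, and, with all time norms taken over $(0,\infty)$,
\[
N(\bv,p):=\|\partial_t\bv\|_{L^qL^q}+\|\bv\|_{L^qW^{2,q}}+\|\nabla p\|_{L^qL^q}
\le C\big(\|\bff\|_{L^qL^q}+\|\bv_0\|_X\big).
\]
\end{lemma}

A \emph{weak solution} of \eqref{NS} is a field $\bu\in L^\infty(0,T;\mathbf H)\cap L^2(0,T;\mathbf V)$, weakly continuous in $\mathbf H$, that satisfies the equation against solenoidal test fields of compact support. It is a \emph{Leray-Hopf solution} if it also satisfies the energy inequality, in which case $\nu\int_0^T\|\nabla\bu\|^2dt\le\frac12\|\bu_0\|^2$. For every weak solution, $\bff=-(\bu\cdot\nabla)\bu$ lies in $L^{5/4}(Q_T)\subset L^q(Q_T)$. If $\nu=1$ and $\bu_0\in\mathbf V$, uniqueness for the linear problem shows that $\bu$ is the solution in Lemma \ref{MR} with this force \cite{GS}. In particular $\nabla\bu$ and $p$ have traces in $L^q(\Sigma_T)$.

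Fix $r_0\in(0,1)$ so small that the signed distance $\delta$ to $\Gamma$ is smooth within distance $4r_0$ of $\Gamma$, and that for each $x_0\in\Gamma$ the set $\Gamma\cap B(x_0,4r_0)$ is a graph of small slope and $|\Omega\cap B(x_0,2r_0)|\le|\Omega|/2$. The next lemma is the rescaled boundary estimate for the Neumann problem \cite{ADN}.

\begin{lemma}\label{neumann}
Let $x_0\in\Gamma$ and $r\le r_0$. Let $\phi$ be smooth up to $\Gamma$ and harmonic in $\Omega\cap B(x_0,4r)$, with $\partial_{\bn}\phi=0$ on $\Gamma\cap B(x_0,4r)$. Then
\[
|\nabla^k\phi|\le Cr^{-k-3/2}\|\nabla\phi\|_{L^q(\Omega\cap B(x_0,4r))}\quad\text{in }\Omega\cap B(x_0,2r),\qquad k=1,2,3 .
\]
\end{lemma}

Finally, let $S_\epsilon$ be the heat semigroup in $\Omega$ with the Neumann condition. Its kernel is positive, symmetric, and smooth on $\overline\Omega\times\overline\Omega$. It is a contraction on $L^1$ and on $L^\infty$, and $\|\nabla S_\epsilon h\|_s\le C\epsilon^{-1/2}\|h\|_s$ for $s=2,\infty$ \cite[Lemma 1.3]{Win}. We need a commutator estimate of DiPerna-Lions type \cite{DL}. The proof uses the semigroup interpolation of Ambrosio and Trevisan \cite{AT}.

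\begin{lemma}\label{comm}
For $\bb\in\mathbf V$, $h\in L^2(\Omega)$, $\psi\in C_c^\infty(\Omega)$ and $0<\epsilon\le1$,
\[
\big|(h,\bb\cdot\nabla S_\epsilon\psi)+(\bb\cdot\nabla S_\epsilon h,\psi)\big|\le C\|\nabla\bb\|\,\|h\|\,\|\psi\|_\infty .
\]
\end{lemma}
\begin{proof}
By density we may take $\bb\in C^\infty_{c,\sigma}$ and $h\in C_c^\infty(\Omega)$. Put $h_s=S_sh$, $\psi_s=S_{\epsilon-s}\psi$ and $J(s)=(\bb\cdot\nabla h_s,\psi_s)$. The quantity to be bounded is $J(\epsilon)-J(0)$. Since $\bb$ is solenoidal with compact support,
\[
J'(s)=-(\Delta h_s,\bb\cdot\nabla\psi_s)-(\bb\cdot\nabla h_s,\Delta\psi_s)
=\int_\Omega(\partial_ib_j+\partial_jb_i)\,\partial_ih_s\,\partial_j\psi_s\,dx .
\]
Thus $|J'(s)|\le Cs^{-1/2}(\epsilon-s)^{-1/2}\|\nabla\bb\|\,\|h\|\,\|\psi\|_\infty$. Integration over $(0,\epsilon)$ gives the claim.
\end{proof}

\section{The Stokes pressure on the wall}
In this section we estimate the wall values of solutions of the linear system \eqref{stokes}. Write
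\[
[\bv]_\Gamma=\|\nabla\bv\|_\Gamma+\|p_s(\bv)\|_\Gamma .
\]

\begin{theorem}\label{wall}
Let $\bv_0\in\mathbf V$ and $\bff\in L^q(Q_T)$, with $\bff/d\in L^1(Q_T)$. Then the traces of $p_e(\bff)$, $p_s(\bv)$ and $\nabla\bv$ belong to $L^1(0,T;W^{1,1}(\Gamma))$, and
\begin{equation}\label{wallest}
\int_0^T\big(\|p_e(\bff)\|_\Gamma+[\bv]_\Gamma\big)\,dt\le C\big(\|\bv_0/d\|_1+\|\bff/d\|_{L^1(Q_T)}\big).
\end{equation}
\end{theorem}

We first gain one tangential derivative at points of the wall away from the force. We then sum this local estimate over dyadic scales around a localized impulse. For $z_0=(t_0,x_0)\in[0,\infty)\times\Gamma$ let
\[
\cC_r(z_0)=\{(t,x):\ t>0,\ |t-t_0|<r^2,\ x\in\overline\Omega,\ |x-x_0|<r\}.
\]

\begin{lemma}\label{local}
Let $r\le r_0$. Let $(\bv,p)$ be a solution from Lemma \ref{MR} that is smooth on $(0,\infty)\times\overline\Omega$, with $\bff=\mathbf 0$ in $\cC_{2r}(z_0)$. If $t_0\ge4r^2$, put $N_0=0$. If $t_0<4r^2$, assume that $\bv_0=-\nabla\phi$ in $\Omega\cap B(x_0,4r)$ with $\phi$ as in Lemma \ref{neumann}, and put $N_0=r^{-1/3}\|\nabla\phi\|_{L^q(\Omega\cap B(x_0,4r))}$. Then
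\begin{equation}\label{localest}
\iint_{\cC_r(z_0)\cap\{x\in\Gamma\}}\big(|\nabla_\Gamma\nabla\bv|+|\nabla_\Gamma p|\big)\,dS\,dt\le Cr^{-1/6}\big(N(\bv,p)+N_0\big).
\end{equation}
\end{lemma}

\begin{proof}
We use the classical device of differentiating along a solenoidal field tangent to the boundary. Choose $\chi\in C_c^\infty(B(x_0,2r))$, equal to $1$ on $B(x_0,r)$, with $|\nabla^k\chi|\le Cr^{-k}$. Choose $\theta\in C_c^\infty(t_0-4r^2,t_0+4r^2)$, equal to $1$ for $|t-t_0|\le r^2$, with $0\le\theta\le1$ and $|\theta'|\le Cr^{-2}$. For a coordinate vector $\mathbf e$ set
\[
\bZ=\nabla(\chi\delta)\times\mathbf e .
\]
Then $\dv\bZ=0$, $\bZ=\pm\chi\,\bn\times\mathbf e$ on $\Gamma$, and $|\nabla^k\bZ|\le Cr^{-k}$ for $0\le k\le3$. Define
\[
\bw=\theta\big((\bZ\cdot\nabla)\bv-(\bv\cdot\nabla)\bZ\big),\qquad\pi=\theta\,\bZ\cdot\nabla p .
\]
The Lie bracket of solenoidal fields is solenoidal, so $\dv\bw=0$. Also $\bw=\mathbf 0$ on $\Gamma$ for $t>0$, because $\bZ$ is tangent and $\bv$ vanishes there. Since $\bff=\mathbf 0$ on the support of $\theta\bZ$, the product rule gives
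\[
\partial_t\bw-\Delta\bw+\nabla\pi=\mathbf R,\qquad
|\mathbf R|\le C\big(r^{-1}|\nabla^2\bv|+r^{-1}|\nabla p|+r^{-2}|\nabla\bv|+r^{-3}|\bv|\big)\mathbf 1_{\cC_{2r}(z_0)} .
\]
By H\"older's inequality and the embeddings $W^{2,q}\subset H^1\subset L^6$,
\[
r^{-1}\|\nabla\bv\|_{L^q(\Omega\cap B(x_0,2r))}+r^{-2}\|\bv\|_{L^q(\Omega\cap B(x_0,2r))}\le C\|\bv\|_{2,q}.
\]
Hence $\|\mathbf R\|_{L^qL^q}\le Cr^{-1}N(\bv,p)$.

If $t_0\ge4r^2$, then $\bw(0)=\mathbf 0$. Otherwise $\bw(0)$ is a multiple of the bracket of two smooth solenoidal fields tangent to $\Gamma$, and so it lies in $W^{1,q}\cap L^q_\sigma$. Lemma \ref{neumann} gives
\[
\|\bw(0)\|_q+r\|\bw(0)\|_{1,q}\le Cr^{-1}\|\nabla\phi\|_{L^q(\Omega\cap B(x_0,4r))}.
\]
In both cases \eqref{X} yields $\|\bw(0)\|_X\le Cr^{-1}N_0$.

The smooth field $\bw$ satisfies Duhamel's formula on $(s,\infty)$ for each $s>0$. As $s\to0$ we have $\bv(s)\to\bv_0$ in $L^q$, so $\bw(s)\to\bw(0)$ in the dual of $W^{1,6}$. Pair the formula with a field in $C^\infty_{c,\sigma}$, move the semigroup onto that field, and let $s\to0$. This shows that $\bw$ is given by \eqref{duhamel} with data $\bw(0)$ and $\mathbf R$. Lemma \ref{MR} therefore gives
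\[
\|\nabla^2\bw\|_{L^qL^q}+\|\nabla\pi\|_{L^qL^q}\le Cr^{-1}\big(N(\bv,p)+N_0\big).
\]

At each time, $\nabla\bw$ and $\pi$ vanish on at least half of $\Omega$. We may thus combine the trace inequality in $W^{1,1}(\Omega)$ with Poincar\'e's inequality. Since $|\cC_{2r}(z_0)|\le Cr^5$, H\"older's inequality then gives
\begin{equation}\label{l1}
\int_0^\infty\!\!\int_\Gamma\big(|\nabla\bw|+|\pi|\big)
\le C\int_0^\infty\!\!\int_\Omega\big(|\nabla^2\bw|+|\nabla\pi|\big)
\le Cr^{5/6}\,r^{-1}\big(N(\bv,p)+N_0\big).
\end{equation}
On the wall part of $\cC_r(z_0)$ we have
\[
|(\bn\times\mathbf e)\cdot\nabla p|=|\pi|,\qquad
|((\bn\times\mathbf e)\cdot\nabla)\nabla\bv|\le|\nabla\bw|+Cr^{-1}|\nabla\bv| .
\]
The trace embedding $W^{1,q}(\Omega)\subset L^{4/3}(\Gamma)$ and H\"older's inequality in space and time show that
\begin{equation}\label{l2}
r^{-1}\iint_{\cC_r(z_0)\cap\{x\in\Gamma\}}|\nabla\bv|\le Cr^{-1}r^{1/2}r^{1/3}\|\bv\|_{L^qW^{2,q}}\le Cr^{-1/6}N(\bv,p).
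\end{equation}
As $\mathbf e$ runs over the three coordinate vectors, $\sum_{\mathbf e}|(\bn\times\mathbf e)\cdot\nabla h|^2=|\nabla_\Gamma h|^2$. So \eqref{l1} and \eqref{l2} imply \eqref{localest}.
\end{proof}

An impulse $\ba$ applied at time zero creates the Euler pressure $p_e(\ba)$ instantaneously, and the Stokes pressure of $e^{-tA}\cP\ba$ afterwards. The next lemma bounds both.

\begin{lemma}\label{impulse}
For every $\ba\in C_c^\infty(\Omega)^3$,
\begin{equation}\label{impest}
\|p_e(\ba)\|_\Gamma+\int_0^\infty[e^{-tA}\cP\ba]_\Gamma\,dt\le C\|\ba/d\|_1 .
\end{equation}
\end{lemma}

\begin{proof}
For $y\in\Omega$ put $\ell=\min\{d(y),1\}$. Cover the support of $\ba$ by finitely many balls $B(y,\ell/8)$, and take a subordinate nonnegative partition of unity. On each ball $d\le C\ell$. It is therefore enough to assume that $\ba$ is supported in $B(y,\ell/8)$ with $\|\ba\|_1=1$, and to bound the left side of \eqref{impest} by $C\ell^{-1}$.

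\medskip\noindent{\bf Step 1: Smoothing the impulse without changing the wall values.}
Let $\eta$ be a radial mollifier supported in $B(0,\ell/8)$, obtained by rescaling a fixed one. Let $E=1/(4\pi|x|)$ and $G=E-E*\eta$. By Newton's theorem, $G$ vanishes outside $B(0,\ell/8)$. By scaling, $\|\nabla G\|_{L^1(\mathbb R^3)}\le C\ell$. Since $-\Delta(G*\ba)=\ba-\eta*\ba$, we have
\[
\ba=\ba_1+\curl\bg+\nabla h,\qquad\ba_1=\eta*\ba,\quad\bg=\curl(G*\ba),\quad h=-\dv(G*\ba).
\]
The three functions $\ba_1$, $\bg$, $h$ are smooth and supported in $B(y,\ell/4)$, and
\begin{equation}\label{a1}
\|\ba_1\|_q+\ell\|\ba_1\|_{1,q}\le C\ell^{-1/2},\qquad\|\bg\|_1\le C\ell .
\end{equation}
Put $\phi=p_e(\ba_1)$. Then $p_e(\ba)=\phi$ on $\Gamma$, and $\cP\ba=\cP\ba_1+\curl\bg$. The function $\phi$ is harmonic outside the support of $\ba_1$, satisfies $\partial_{\bn}\phi=0$ on $\Gamma$, and obeys $\|\nabla\phi\|_q\le C\ell^{-1/2}$.

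Let $\mathbf G(t)$ solve the heat equation in $\mathbb R^3$ with initial value $\bg$. Let $\zeta$ be a rescaled cut-off, equal to $1$ on $[0,\ell^2/8]\times B(y,3\ell/8)$ and supported in $[0,\ell^2/4)\times B(y,\ell/2)$. Put $\bU=\curl(\zeta\mathbf G)$. Then $\bU(0)=\curl\bg$ and $\bU(t)\in C^\infty_{c,\sigma}$. Consequently $\bU$ contributes neither to the Stokes pressure nor to the wall value of the velocity gradient. Moreover
\[
\bff:=-(\partial_t-\Delta)\bU=-\curl\big((\partial_t\zeta-\Delta\zeta)\mathbf G-2(\nabla\zeta\cdot\nabla)\mathbf G\big).
\]
The derivatives of $\zeta$ are supported at parabolic distance at least $\ell/8$ from $\{0\}\times\operatorname{supp}\bg$. There the heat kernel gives $|\nabla^k\mathbf G|\le C\ell^{-3-k}\|\bg\|_1$ for $k\le2$. Hence $|\bff|\le C\ell^{-5}$ and $\|\bff\|_{L^qL^q}\le C\ell^{-5/6}$. Since $\bff(t)\in C^\infty_{c,\sigma}$, we also have $p_e(\bff)=0$.

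It follows that $\bv=e^{-tA}\cP\ba-\bU$ and $p=p_s(\bv)$ solve \eqref{stokes} with force $\bff$ and initial value $\cP\ba_1=\ba_1-\nabla\phi$. They are smooth on $(0,\infty)\times\overline\Omega$, and $[\bv]_\Gamma=[e^{-tA}\cP\ba]_\Gamma$. By Lemma \ref{MR}, \eqref{X} and \eqref{a1},
\begin{equation}\label{N}
N(\bv,p)\le C\ell^{-5/6}.
\end{equation}

\medskip\noindent{\bf Step 2: Summation over dyadic scales.}
Let $R_*=\max\{1,\operatorname{diam}\Omega\}$ and $\kappa=\min\{1/16,r_0/R_*\}$. For $R=2^j\ell\le R_*$ with $j\ge0$, put $r=\kappa R$ and
\[
\Sigma^R=\big\{(t,x)\in(0,\infty)\times\Gamma:\ R\le\max\{|x-y|,\sqrt t\}<2R\big\}.
\]
Since $d(y)\ge\ell$, these sets cover $(0,1)\times\Gamma$. Each $\Sigma^R$ is covered by at most $C$ cylinders $\cC_r(z_0)$ with $z_0\in\Sigma^R$.

We check the hypotheses of Lemma \ref{local} for such a cylinder. On $\cC_{2r}(z_0)$ we have $\max\{|x-y|,\sqrt t\}\ge3R/4>\ell/2$, so $\bff=\mathbf 0$ there. If $t_0<4r^2$, then $|x_0-y|\ge R$, and $B(x_0,4r)$ misses the support of $\ba_1$. Thus $\bv_0=-\nabla\phi$ in $\Omega\cap B(x_0,4r)$, and $N_0\le Cr^{-1/3}\ell^{-1/2}\le C\ell^{-5/6}$. Lemma \ref{local} and \eqref{N} now give
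\[
\int_0^1\!\!\int_\Gamma\big(|\nabla_\Gamma\nabla\bv|+|\nabla_\Gamma p|\big)\le C\sum_{j\ge0}(2^j\ell)^{-1/6}\ell^{-5/6}\le C\ell^{-1}.
\]
In the same way, cover $\Gamma\cap\{R\le|x-y|<2R\}$ by at most $C$ balls of radius $r$ centered in this set. Lemma \ref{neumann} gives
\[
\int_\Gamma|\nabla\phi|\le C\sum_{j\ge0}(2^j\ell)^{2}(2^j\ell)^{-5/2}\ell^{-1/2}\le C\ell^{-1}.
\]

\medskip\noindent{\bf Step 3: Lower order terms and large times.}
The trace inequality, the normalization of the pressures and \eqref{N} give
\[
\int_\Gamma|\phi|+\int_0^1\!\!\int_\Gamma\big(|\nabla\bv|+|p|\big)\le C\|\nabla\phi\|_q+CN(\bv,p)\le C\ell^{-1}.
\]
The force vanishes for $t\ge1/4$, so $\bv(t)=e^{-(t-1/2)A}\bv(1/2)$ for $t\ge1/2$. For $t\ge1$ we therefore have
\[
[\bv(t)]_\Gamma\le C\|\bv(t)\|_{3,q}\le Ce^{-ct}\|\bv(1/2)\|_q\le Ce^{-ct}N(\bv,p)\le Ce^{-ct}\ell^{-1}.
\]
Together with Step 2, this proves the lemma.
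\end{proof}

\begin{proof}[Proof of Theorem \ref{wall}]
Suppose first that $\bv_0\in C^\infty_{c,\sigma}$ and $\bff\in C_c^\infty(Q_T)^3$. The integral in \eqref{duhamel} then converges in $W^{2,q}$, by Lemma \ref{MR} and \eqref{X} applied to $\cP\bff(s)$. The traces of $\nabla\bv$ and $p_s(\bv)$ can thus be taken under the integral, and
\[
\int_0^T[\bv]_\Gamma\,dt\le\int_0^\infty[e^{-tA}\bv_0]_\Gamma\,dt+\int_0^T\!\!\int_0^\infty[e^{-tA}\cP\bff(s)]_\Gamma\,dt\,ds .
\]
Lemma \ref{impulse}, applied to $\bv_0$ and to each $\bff(s)$, gives \eqref{wallest}.

In general, approximate $\bv_0$ in $H^1$ by fields in $C^\infty_{c,\sigma}$. By \eqref{hardy}, the approximation also converges in $L^1(d^{-1}dx)$. Approximate $\bff$ by fields in $C_c^\infty(Q_T)^3$, both in $L^q$ and in $L^1(d^{-1}dx\,dt)$. The corresponding traces converge in $L^q(\Sigma_T)$ by Lemma \ref{MR}. They are Cauchy in $L^1(0,T;W^{1,1}(\Gamma))$ by \eqref{wallest} applied to differences. The theorem follows.
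\end{proof}

\section{Vorticity estimates}
We now return to the Navier-Stokes equations and prove the main result.

\begin{theorem}\label{main}
Let $\nu>0$, $0<T<\infty$ and $\bu_0\in\mathbf V$. Let $\bu$ be any weak solution of \eqref{NS}, with the pressure normalized to have mean zero on $\Gamma$. Put
\[
K=\|\curl\bu_0\|_1+\|\bu_0/d\|_1+\int_0^T\|\nabla\bu\|^2dt .
\]
Then, with $C$ depending only on $\Omega$,
\begin{align}
\int_0^T\big(\|p\|_\Gamma+\nu\|p_s(\bu)\|_\Gamma+\nu\|\nabla\bu\|_\Gamma\big)\,dt&\le CK,\label{m1}\\
\operatorname*{ess\,sup}_{0<t<T}\|\bom(t)\|_1&\le CK,\label{m2}\\
\|\nabla^2\bu\|_{L^{4/3,4}(Q_T)}^{4/3}+\|\nabla p_s(\bu)\|_{L^{4/3,4}(Q_T)}^{4/3}&\le C\nu^{-2/3}K,\label{m3}\\
\|\nu\bom\|_{L^{3/2,3}(\Sigma_T)}^{3/2}&\le C\nu K.\label{m4}
\end{align}
For a Leray-Hopf solution, $\nu K\le C\nu\|\nabla\bu_0\|+\frac12\|\bu_0\|^2$ independently of $T$.
\end{theorem}

\begin{proof}
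The last assertion follows from \eqref{hardy} and the energy inequality. The substitution $\bu(t)=\nu\tilde\bu(\nu t)$, $p(t)=\nu^2\tilde p(\nu t)$ produces a solution with unit viscosity and replaces $K$ by $K/\nu$. It also produces the stated powers of $\nu$. So we assume $\nu=1$.

\medskip\noindent{\bf Step 1: The vorticity flux through the wall.}
Let $\bff=-(\bu\cdot\nabla)\bu$. As in Kato's treatment of the boundary layer \cite{Kato}, Hardy's inequality gives
\[
\|\bff/d\|_{L^1(Q_T)}\le\int_0^T\|\bu/d\|\,\|\nabla\bu\|\,dt\le C\int_0^T\|\nabla\bu\|^2dt .
\]
Since $p=p_e(\bff)+p_s(\bu)$, Theorem \ref{wall} yields \eqref{m1}.

We next derive the vorticity equation together with its boundary condition. For almost every $t$ we have $\bu\in W^{2,q}\cap\mathbf V$ and $\bom\in W^{1,q}\cap L^2$. Also $\bom\cdot\bn=0$ on $\Gamma$, because $\bu$ vanishes there, and the traces of $\bom$ and $p$ lie in $W^{1,1}(\Gamma)$ by \eqref{m1}. Let $\bphi\in C^\infty(\overline\Omega)^3$. Then $(\bom,\bphi)=(\bu,\curl\bphi)$, so
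\[
\frac{d}{dt}(\bom,\bphi)=\big(\Delta\bu-\nabla p-(\bu\cdot\nabla)\bu,\ \curl\bphi\big).
\]
For the viscous term we use $\Delta\bu=-\curl\bom$, $\dv\bom=0$ and $\bom\cdot\bn=0$:
\begin{align*}
(\Delta\bu,\curl\bphi)&=-(\nabla\bom,\nabla\bphi)+\int_\Omega\partial_i\omega_j\,\partial_j\varphi_i
=-(\nabla\bom,\nabla\bphi)+\int_\Gamma n_i\,\bom\cdot\nabla_\Gamma\varphi_i\\
&=-(\nabla\bom,\nabla\bphi)-\int_\Gamma\dv_\Gamma(n_i\bom)\,\varphi_i .
\end{align*}
For the pressure, integration by parts on $\Gamma$ gives
\[
-(\nabla p,\curl\bphi)=-\int_\Gamma p\,\bn\cdot\curl\bphi=\int_\Gamma(\bn\times\nabla_\Gamma p)\cdot\bphi .
\]
For the convection term we write $(\bu\cdot\nabla)\bu=\bom\times\bu+\frac12\nabla|\bu|^2$ and use $\bu\in H^1_0$:
\[
-((\bu\cdot\nabla)\bu,\curl\bphi)=-\int_\Omega\omega_ju_k(\partial_j\varphi_k-\partial_k\varphi_j)
=((\bom\cdot\nabla)\bu,\bphi)+(\bom,(\bu\cdot\nabla)\bphi).
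\]
Adding these identities, we obtain for almost every $t$ and every $\bphi$
\begin{equation}\label{vort}
\frac{d}{dt}(\bom,\bphi)+(\nabla\bom,\nabla\bphi)-(\bom,(\bu\cdot\nabla)\bphi)=((\bom\cdot\nabla)\bu,\bphi)+\int_\Gamma\bj\cdot\bphi ,
\end{equation}
where $j_i=(\bn\times\nabla_\Gamma p)_i-\dv_\Gamma(n_i\bom)$. By \eqref{m1},
\begin{equation}\label{flux}
\|\bj\|_{L^1(\Sigma_T)}\le CK .
\end{equation}
Thus each Cartesian component of $\bom$ solves a Neumann problem whose interior source and boundary flux are bounded in $L^1$ by $CK$.

\medskip\noindent{\bf Step 2: The $L^1$ bound and a level set estimate.}
With \eqref{flux} in hand we can use the truncation method of \cite{Con,Lions}; see also \cite{BG}. For $0<\epsilon\le1$ let $\bom^\epsilon=S_\epsilon\bom$, componentwise. We have $(\bom^\epsilon,\bpsi)=(\bu,\curl S_\epsilon\bpsi)$ and $\bu\in W^{1,q}(0,T;L^q)$. Hence $\bom^\epsilon\in W^{1,q}(0,T;C^2(\overline\Omega))$, and $\partial_{\bn}\bom^\epsilon=\mathbf 0$ on $\Gamma$. Define
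\begin{equation}\label{smooth}
\mathbf h^\epsilon=\partial_t\bom^\epsilon+(\bu\cdot\nabla)\bom^\epsilon-\Delta\bom^\epsilon .
\end{equation}
Take $\bphi=S_\epsilon\bpsi$ in \eqref{vort}, with $\bpsi\in C_c^\infty(\Omega)^3$. Since $(\nabla\bom,\nabla S_\epsilon\bpsi)=-(\Delta\bom^\epsilon,\bpsi)$, we find
\[
(\mathbf h^\epsilon,\bpsi)=\Big\{(\bom,(\bu\cdot\nabla)S_\epsilon\bpsi)+((\bu\cdot\nabla)S_\epsilon\bom,\bpsi)\Big\}
+((\bom\cdot\nabla)\bu,S_\epsilon\bpsi)+\int_\Gamma\bj\cdot S_\epsilon\bpsi .
\]
Lemma \ref{comm} bounds the braces, and $\|S_\epsilon\bpsi\|_\infty\le\|\bpsi\|_\infty$. Therefore $\|\mathbf h^\epsilon\|_1\le C\|\nabla\bu\|^2+\|\bj\|_{L^1(\Gamma)}$. By \eqref{flux},
\begin{equation}\label{heps}
\|\mathbf h^\epsilon\|_{L^1(Q_T)}\le CK\quad\text{uniformly in }\epsilon .
\end{equation}

For $M>0$ let $\beta(\xi)=(M^2+|\xi|^2)^{1/2}-M$ on $\mathbb R^3$. It satisfies
\[
0\le\beta(\xi)\le|\xi|,\qquad|D\beta|\le1,\qquad D^2\beta(\xi)\ge M^2(M^2+|\xi|^2)^{-3/2}I .
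\]
In particular $D^2\beta\ge(12M)^{-1}I$ for $|\xi|\le2M$. Multiply \eqref{smooth} by $D\beta(\bom^\epsilon)$ and integrate over $Q_t$. The transport term vanishes, and the Neumann condition removes the boundary term. Using \eqref{heps} and $\|\bom^\epsilon(0)\|_1\le\|\curl\bu_0\|_1$, we get for all $t\le T$
\begin{equation}\label{kato}
\int_\Omega\beta(\bom^\epsilon(t))+\frac1{12M}\iint_{Q_t\cap\{|\bom^\epsilon|\le2M\}}|\nabla\bom^\epsilon|^2\le CK .
\end{equation}
Letting $M\to0$ gives $\|\bom^\epsilon(t)\|_1\le CK$. For almost every $t$ we have $\bom^\epsilon(t)\to\bom(t)$ in $L^2$, and \eqref{m2} follows.

Now fix $M$. Choose a smooth map $\Theta:\mathbb R^3\to\mathbb R^3$ with $\Theta(\xi)=\xi$ for $|\xi|\le M$, $\Theta(\xi)=0$ for $|\xi|\ge2M$, and $|D\Theta|\le C$. By \eqref{kato}, $\|\nabla\Theta(\bom^\epsilon)\|_{L^2(Q_T)}^2\le CKM$. Since $\Theta(\bom^\epsilon)\to\Theta(\bom)$ in $L^2(Q_T)$, the same bound holds for $\nabla\Theta(\bom)$. The chain rule in $W^{1,q}$ then gives
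\begin{equation}\label{level}
\iint_{Q_T\cap\{|\bom|\le M\}}|\nabla\bom|^2\le CKM\qquad\text{for all }M>0 .
\end{equation}

\medskip\noindent{\bf Step 3: Second derivatives.}
Recall that $\|\bom\|_{L^2(Q_T)}^2=\int_0^T\|\nabla\bu\|^2dt\le K$. Given $\tau>0$, let $M=\bom^*(\tau)$, with the rearrangement taken on $Q_T$. Then $|\{|\bom|>M\}|\le\tau$. By \eqref{level}, which extends to $M=0$ by monotonicity,
\[
|\{|\nabla\bom|>\lambda\}|\le\tau+CKM\lambda^{-2},\qquad\lambda>0 .
\]
Hence $(\nabla\bom)^*(2\tau)^2\le CK\bom^*(\tau)/\tau$, and
\[
\|\nabla\bom\|_{L^{4/3,4}(Q_T)}^4=\int_0^\infty\tau^2\,(\nabla\bom)^*(\tau)^4\,d\tau\le CK^2\int_0^\infty\bom^*(\tau)^2\,d\tau\le CK^3 .
\]
At almost every time, $-\Delta\bu=\curl\bom$ in $\Omega$ with $\bu=\mathbf 0$ on $\Gamma$, and $\nabla p_s(\bu)=-(I-\cP)\curl\bom$. The linear operators taking $\curl\bom$ to $\nabla^2\bu$ and to $\nabla p_s(\bu)$ are bounded on $L^s(Q_T)$ for $1<s<\infty$, with norms independent of $T$. By real interpolation they are bounded on $L^{4/3,4}(Q_T)$. This proves \eqref{m3}.

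\medskip\noindent{\bf Step 4: The wall shear stress.}
Let $m(M)$ be the measure of $\{|\bom|>M\}$ in $Q_T$, and let $\mu(M)$ be the measure of the corresponding set in $\Sigma_T$. Apply the trace inequality in $W^{1,1}(\Omega)$ to $\min\{(|\bom|-M)_+,M\}$ and integrate in time. The gradient of this function vanishes outside $\{M<|\bom|\le2M\}$. The Cauchy-Schwarz inequality and \eqref{level} therefore give
\[
M\mu(2M)\le C\big(KM\,m(M)\big)^{1/2}+CM\,m(M).
\]
By Chebyshev's inequality, $M^2m(M)\le K$. For $M\ge1$ it follows that
\[
M^3\mu(2M)^2\le CKM^2m(M)+CM^3m(M)^2\le CKM^2m(M).
\]
For $M\le2$ we use instead $\mu(M)\le CK/M$, which follows from \eqref{m1}. Altogether,
\[
\|\bom\|_{L^{3/2,3}(\Sigma_T)}^3=\frac32\int_0^\infty M^3\mu(M)^2\frac{dM}M
\le CK^2+CK\int_1^\infty M\,m(M)\,dM\le CK^2 .
\]
This is \eqref{m4}, and the proof is complete.
\end{proof}

\section{Vanishing viscosity and concluding remarks}
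\subsection{Vanishing viscosity}
On $\Gamma$ we have $|\bom|=|\partial_{\bn}\bu|$, so $\nu|\bom|$ is the magnitude of the wall shear stress. After a positive time, it is controlled by the energy dissipation alone, even for $L^2$ initial data.

\begin{corollary}\label{cor}
Let $\bu$ be a weak solution of \eqref{NS} with $\bu_0\in\mathbf H$, and let $D_\nu=\nu\int_0^T\|\nabla\bu\|^2dt$. Then for $0<t_*<T$,
\[
\|\nu\bom\|_{L^{3/2,3}((t_*,T)\times\Gamma)}^{3/2}\le C\Big(D_\nu+\big(\nu D_\nu/t_*\big)^{1/2}\Big).
\]
\end{corollary}
\begin{proof}
Choose $t_0\in(0,t_*)$ such that $\bu(t_0)\in\mathbf V$ and $\|\nabla\bu(t_0)\|^2\le D_\nu/(\nu t_*)$. Apply Theorem \ref{main} on $(t_0,T)$. By \eqref{hardy}, the corresponding constant satisfies $\nu K\le C\nu\|\nabla\bu(t_0)\|+D_\nu$.
\end{proof}

The same choice of $t_0$ gives \eqref{m1}--\eqref{m3} on $(t_*,T)$ for data in $\mathbf H$.

Consider now Leray-Hopf solutions with bounded initial energy, and let $\nu\to0$. Then $D_\nu$ is bounded, so the wall shear stress stays bounded in $L^{3/2,3}((t_*,T)\times\Gamma)$. If these solutions converge in $L^\infty(0,T;L^2)$ to a smooth Euler flow, then $D_\nu\to0$ \cite{Kato}. In that case Corollary \ref{cor} shows that the wall shear stress tends to zero in the norm of this space.

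\subsection{Concluding remarks}
We have shown that the total vorticity flux through a no-slip wall is bounded by the initial data and $\int_0^T\|\nabla\bu\|^2dt$. The latter is the same quantity that bounds vortex stretching in the interior. For this reason the estimates of Constantin and Lions persist up to the boundary. The argument uses neither the energy inequality nor its local form, so it applies to every weak solution in the energy class.

We have not reached the strong endpoints $\nabla^2\bu\in L^{4/3}(Q_T)$ and $\bom\in L^{3/2}(\Sigma_T)$. In the interior, the estimate of \cite{VY21} for suitable solutions has a smaller second Lorentz index than \eqref{m3}, and we do not know whether that refinement extends to the wall.

\end{document}
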